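# Logarithmic moduli of sheaves on surfaces: stability and projectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Gieseker–Maruyama moduli space across an arbitrary projective simple normal crossings degeneration of surfaces. The extension is an open substack of the stack of logarithmically flat sheaves on expansions, and it has a projective good moduli space. The rank is any positive integer, the special fibre may have triple points, and strictly semistable sheaves are allowed. The construction first imposes transversality in one tropical direction by geometric invariant theory. The logarithmic Quot space relative to the resulting moduli stack is then shown to be a moduli stack of sheaves. For regular surfaces and coprime invariants we obtain virtual classes that are compatible with the degeneration.

## Introduction

After a base change, every one-parameter family of smooth projective surfaces has a simple normal crossings limit. We consider the following question.

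> **What is the limit of the moduli space of semistable sheaves on these surfaces?**

Let $B$ be a smooth affine complex curve, with an étale coordinate $t$ that vanishes at a single point $0$. Put $B^\circ=B\setminus 0$. Let $X\to B$ be a projective morphism from a smooth threefold, with connected fibres. We assume that it is smooth over $B^\circ$ and that $X_0$ is a reduced simple normal crossings divisor. Fix a relatively ample line bundle $H$ and the Hilbert polynomial
$$P(a)=p_2a^2+p_1a+p_0$$
of a sheaf of rank $r>0$. Write $\mathfrak M^\circ\to B^\circ$ for the stack of Gieseker semistable sheaves with this Hilbert polynomial.

Simpson's moduli space of sheaves on $X_0$ is one limit [Sim]. Its sheaves are usually not perfect complexes, so the deformation theory of $\mathfrak M^\circ$ does not extend to it. Logarithmic geometry suggests using sheaves on expansions of $X_0$ that are transverse to all strata.

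> **Goal:** find an open substack of the stack of logarithmically flat sheaves on expansions that extends $\mathfrak M^\circ$ and has a projective moduli space.

### 0.1 Key outcomes

We achieve this goal for every $X$, $H$ and $P$ as above. Kennedy-Hunt constructed the logarithmic Quot space and proposed using it, with geometric invariant theory, to build logarithmic moduli of Gieseker semistable sheaves [KH]. The same problem is posed in [KHR]. This paper solves it for sheaves of positive rank on degenerating surfaces.

### 0.2 The moduli space

Families of expansions and logarithmic flatness are recalled in Section 1. We say that $P$ is *coprime* if the integers $P(a)$, for $a\in\mathbb Z$, have no common factor.

**Theorem A.** After a ramified base change of $B$, there is a family of expansions $\mathcal Y\to\mathcal A$ of $X$, with $\mathcal A$ flat and logarithmically étale over $B$, and an open substack of finite type
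$$\mathfrak M\subset \mathrm{Coh}(\mathcal Y/\mathcal A)$$
with the following properties.

**Transversality.** Every sheaf in $\mathfrak M$ is logarithmically flat, has Hilbert polynomial $P$, and has a two-term locally free resolution.

**General fibre.** The restriction of $\mathfrak M$ to $B^\circ$ is $\mathfrak M^\circ$.

**Projectivity.** The stack $\mathfrak M$ has a good moduli space that is projective over $B$.

**Coprime case.** If $P$ is coprime, every sheaf in $\mathfrak M$ is simple. The rigidification $\mathsf M$ of $\mathfrak M$ by the scalars is then a Deligne–Mumford stack, proper over $B$.

Since $\mathfrak M$ is open, its deformation theory relative to $\mathcal A$ is that of the sheaves. For a line bundle $L$ on $X$, let $\mathsf M_L\subset\mathsf M$ be the locus where the determinant is the twist of $L$ by a piecewise linear function.

**Theorem B.** Suppose that $P$ is coprime and that $H^1(X_b,\mathcal O)=0$ for $b\ne0$.

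1. The locus $\mathsf M_L$ is open and closed. It has a perfect obstruction theory over $\mathcal A$, with obstruction spaces $\mathrm{Ext}^2(F,F)_0$.
2. The usual virtual class of the general fibre specialises to $\sum_\rho m_\rho[\mathsf M_{L,\rho}]^{\rm vir}$. Here $\sum_\rho m_\rho\mathcal A_\rho$ is the special fibre of $\mathcal A$, and $\mathsf M_{L,\rho}$ is the preimage of $\mathcal A_\rho$.
3. If moreover $\omega_{X/B}$ is trivial, then $\mathsf M_L$ is logarithmically smooth over $B$.

### 0.3 Stability and the logarithmic Quot space

The classical construction presents a sheaf $F$ as a quotient of $H^0(F\otimes H^m)\otimes H^{-m}$ and divides the Quot scheme by a general linear group. This needs $H^1(F\otimes H^m)=0$. On an expansion $H$ is not ample, and near a triple point this group can be nonzero for all large $m$. Section 6.1 gives an example.

The cause is that expansions have two-dimensional fibres over the triple points. We therefore treat the two tropical directions differently.

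> **Slogan:** use stability to make a sheaf transverse in one direction, and the logarithmic Quot space to make it transverse in the other.

For the first direction we insert a long chain of ruled surfaces and linearise its torus action. Each node of the chain has a nonnegative defect, which vanishes exactly when the sheaf is transverse there. The Hilbert–Mumford criterion forces all defects to vanish. After this, the remaining modifications behave as though their fibres were curves, and the higher direct images disappear.

### 0.4 Structure of the paper

The construction runs from left to right in the diagram
$$\mathfrak S\ \supset\ \mathfrak M_1\ \longleftarrow\ \mathfrak G\ \supset\ \mathfrak M .$$
The stack $\mathfrak S$ consists of semistable sheaves on chains. Section 2 constructs its open substack $\mathfrak M_1$. Section 3 shows that logarithmic quotients of sheaves in $\mathfrak M_1$, with the same Hilbert polynomial, form an open substack of the stack of sheaves. Section 4 constructs a projective model $\mathfrak G$ of this relative logarithmic Quot space. Section 5 defines $\mathfrak M$ and proves both theorems.

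### 0.5 Connection to literature

1. **Curves.** Moduli of bundles on expansions go back to Gieseker [Gie] and Nagaraj–Seshadri [NS]. Their bundles are globally generated along the exceptional curves and have torsion-free pushforward. Section 3 follows this idea. It is also related to perverse coherent sheaves on blowups [NY].
2. **Smooth double curves.** Gieseker and Li degenerated moduli of sheaves on surfaces to a union of components meeting along smooth curves [GL]. Kuhn constructed moduli stacks and proved a degeneration formula for surfaces fibred over nodal curves [Kuh]. Neither setting has triple points.
3. **Hilbert and Quot schemes.** These were treated by Li–Wu for smooth double loci [LW], and by Maulik–Ranganathan [MR], Kennedy-Hunt [KH] and Kennedy-Hunt–Ranganathan [KHR] for simple normal crossings. Tschanz gave explicit models for points on surfaces [Tsc]. The idea of obtaining transversality from a torus linearisation on Li's chains is due to Gulbrandsen–Halle–Hulek, for Hilbert schemes of points [GHH].
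4. **Weight polytopes.** Section 4 uses Chow polytopes [KSZ] and a variant of state polytopes. Their relation to logarithmic Quot spaces is discussed in [KHR].
5. **Logarithmic coherent sheaves.** An abelian category of sheaves on all expansions is constructed in [DHKRS]. That paper also announces separate work on moduli of its objects.

### 0.6 Future work

Several things are not proved here. The method does not cover threefolds with quadruple points, where one transverse direction is not enough. Theorem B decomposes the virtual class, but does not write its terms as products over the components of an expansion. Finally, $\mathfrak M$ depends on choices, and its sheaves can have torsion along contracted curves, as in Section 6.2.

## 1. Expansions

### 1.1 Families of expansions

Let $X_1,\dots,X_\nu$ be the components of $X_0$, with equations $x_j\in H^0(\mathcal O(X_j))$. The cone complex $\mathrm{Trop}(X)\subset\mathbb R^\nu_{\ge0}$ has coordinates $\xi_j$. Put $\tau=\sum\xi_j$. The slice $\tau=1$ is the dual complex $\Delta$.

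Let $\Sigma$ be a fan whose coordinates are $\tau\geq0$ and finitely many parameters. Let $\mathsf A_\Sigma\to\mathbb A^1$ be its toric variety, let $T$ be the torus of the parameters, and put
$$\mathcal A=B\times_{\mathbb A^1}[\mathsf A_\Sigma/T].$$
A projective subdivision of $\mathrm{Trop}(X)\times_\tau\Sigma$ defines a modification $\mathcal Y$ of $X\times_B\mathcal A$. We call $\mathcal Y\to\mathcal A$ a *family of expansions* if it is flat with reduced fibres.

We usually specify a subdivision by finitely many hyperplanes, called *walls*. It becomes a family of expansions after a projective subdivision of $\Sigma$ and a dilation of its lattice [AK, Mol]. A dilation entails a ramified base change of $B$. We make these adjustments without comment, and pull back all earlier objects. Points and traits lift along them after a finite extension.

A geometric point of $\mathcal A$ over $0$ belongs to a cone $\sigma$. A point in the interior of $\sigma$ gives a polyhedral subdivision $\Gamma$ of a dilate of $\Delta$. The vertices, edges and two-cells of $\Gamma$ correspond to the components, double curves and point strata of the fibre $Y$. The open stratum $O(v)$ of the component $Y_v$ is a torus torsor over a stratum of $X_0$. The cocharacters of this torus are the lattice directions in the smallest face of $\Delta$ containing $v$.

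A piecewise linear function $\varphi$ with integral slopes defines a line bundle $\mathcal O(\varphi)$. Every family of expansions has a relatively ample bundle of the form $H^a\otimes\mathcal O(\varphi)$.

A *refinement* is a family of expansions $\mathcal Y^+\to\mathcal A^+$ that subdivides the pullback of $\mathcal Y$ along a toric morphism $\mathcal A^+\to\mathcal A$. The induced maps $\rho\colon Y^+\to Y$ satisfy $R\rho_*\mathcal O=\mathcal O$.

### 1.2 Logarithmic flatness

An expansion $Y$ maps smoothly to the corresponding fibre $\mathsf B_Y$ of the family of Artin fans. A sheaf $F$ is *logarithmically flat* if it is flat over $\mathsf B_Y$. This condition is open in flat families.

Such a sheaf is perfect. It is locally free at the generic point of each stratum, so it has the same rank on all components. Its restrictions to strata and its pullbacks to refinements are logarithmically flat, and $R\rho_*\rho^*F=F$.

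**Lemma 1.2.1.** If $F$ is logarithmically flat, then $\chi(F\otimes H^a\otimes\mathcal O(\varphi))$ does not depend on $\varphi$.

*Proof.* A ray in the interior of $\sigma$ exhibits $\mathsf B_Y$ as the special fibre of a flat one-parameter family of stacks. The bundles $\mathcal O(\varphi)$ and $\mathcal O$ agree on its general fibre. They therefore have the same class in the Grothendieck group of coherent sheaves on $\mathsf B_Y$. By flatness, $G\mapsto\chi(F\otimes H^a\otimes G)$ is defined on this group. ∎

### 1.3 Flat limits

We use one result about the logarithmic Quot space, namely the existence of limits.

**Theorem 1.3.1** (Kennedy-Hunt, after Tevelev). Let $S\to\mathcal A$ be a morphism from a trait. Suppose given a logarithmically flat quotient of $\mathcal O^k$ on the generic fibre of $\mathcal Y_S$. After a finite extension, $S$ lifts to a refinement $\mathcal A^+$ on which the pullback of this quotient extends to a logarithmically flat quotient over $S$.

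*Proof.* This is proved in [KH, Section 7] for expansions of $\overline X\times S$, where $\overline X$ is a projective simple normal crossings pair. There the generic point of $S$ has ghost sheaf $0$ or $\mathbb N$. The logarithmic structure on $S$ is given by a sufficiently small cone of dimension at most two. Our trait factors through such a cone.

Let $\overline X$ be a compactification of $X$ whose boundary contains $X_0$. After refining, an expansion of $X\times_BS$ is a strict closed subscheme of an expansion of $\overline X\times S$. Logarithmic flatness means the same on both, and the flat limit is supported on this closed subscheme. ∎

### 1.4 Choosing a direction

If $X_0$ is smooth, we may take $\mathfrak M$ to be Simpson's stack. Otherwise, make a base change of order three. Subdivide each edge of $\Delta$ into three edges, and each triangle into nine in the standard way. The corresponding modification is projective and crepant, and is again a simple normal crossings degeneration. Each new triangle has exactly one vertex that is an old vertex or an old barycentre. We may therefore assume the following.

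**Situation 1.4.1.** We have $X_0=D+D'$, and every triple point lies on both $D$ and $D'$. Write $x$ for the equation of $D$, and $C=D\cap D'$. The function $\eta=\sum_{X_j\subset D}\xi_j$ is nonconstant on each triangle of $\Delta$.

We replace $H$ by an ample bundle $H^e\otimes\mathcal O(\varphi)$ on the new model. This does not change $\mathfrak M^\circ$. It also preserves coprimality, if we first twist so that $P(0)\neq0$ and then take $e$ to be a large prime.

## 2. Transversality in one direction

### 2.1 Chains

Let $B[n]=B\times_{\mathbb A^1}\mathbb A^{n+1}$, with $t=t_0\cdots t_n$. Let $X[n]\to B[n]$ be Li's family of expansions along $C$ [Li]. It is cut out by $n$ ordered walls $\eta=\text{const}$. Dividing by $T=\mathbb G_m^n$ gives a family of expansions $\mathcal Y_1\to\mathcal A_1$.

The ideals $I_i=(x,\ t_0\cdots t_{i-1})$ are invertible on $X[n]$. Here $I_0=\mathcal O$ and $I_{n+1}=\mathcal O(-D)$. Put $J_i=I_{i+1}\otimes I_i^{-1}$.

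A fibre $\pi\colon Y\to X_0$ is a chain consisting of $D'$, some $\mathbb P^1$-bundles over $C$ which we call *bubbles*, and $D$. It has a *node* $C_j\cong C$ for each $j$ with $t_j=0$. This node cuts $Y$ into $Y^-\supset D'$ and $Y^+\supset D$. The bundle $J_i$ is trivial on $Y$ if $t_i\ne0$. At a node,
$$J_j|_{Y^\pm}=\mathcal O(\pm C_j),\qquad I_j|_{Y^-}=\pi^*\mathcal O(-D)(C_j),\qquad I_{j+1}|_{Y^+}=\mathcal O(C_j).\tag{1}$$

Let $F$ be a pure sheaf on $Y$ of rank $r$ on every component. Let $F^\pm$ be its maximal pure two-dimensional quotient on $Y^\pm$. Let $G^\pm\supset F^\pm$ be the hull obtained by extending sections across finite subsets of $C_j$. Then $G^\pm/F^\pm$ has finite length, and $G^\pm|_{C_j}$ is pure.

**Definition 2.1.1.** The sheaf $F$ is *transverse at $C_j$* if it is the gluing of $G^-$ and $G^+$ along an isomorphism of their restrictions to $C_j$.

**Theorem 2.1.2.** For some $n$ there is an open substack $\mathfrak M_1\subset\mathrm{Coh}(\mathcal Y_1/\mathcal A_1)$ that extends $\mathfrak M^\circ$ and has a good moduli space projective over $B$. Its sheaves are pure, have Hilbert polynomial $P$ and rank $r$ on every component, and are transverse at every node. If $P$ is coprime, these sheaves are simple and the rigidification of $\mathfrak M_1$ is Deligne–Mumford.

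The proof uses integers $N\ll n\ll M\ll m\ll\ell$, chosen in this order. Put
$$\mathcal L=H^M\otimes I_1\otimes\dots\otimes I_n=H^M\otimes\bigotimes_iJ_i^{\,n-i}.$$
Let $\mathfrak S$ be the stack of sheaves $F$ on the fibres of $X[n]$ such that

1. $F\otimes H^N$ is Gieseker semistable with respect to $\mathcal L$;
2. $F$ has rank $r$ on every component;
3. $\chi(F\otimes H^a\otimes\bigotimes J_i^{b_i})=P(a)$ for all $a$ and $b_i$.

The last two conditions are open and closed. Over $B^\circ$ we recover the sheaves of $\mathfrak M^\circ$.

### 2.2 Uniform estimates

Fix $F$ in $\mathfrak S$ on a fibre over $t=0$. In this section, *bounded* means bounded in terms of $X$, $H$ and $P$ alone, provided that $M$ is large relative to $N$ and $n$. It is essential that the bounds do not depend on $N$ or $n$.

For a component $S$ of $X_0$, let $\partial S$ be its double locus and let $F_S$ be $F|_S$ modulo torsion. Call a pure two-dimensional sheaf $E$ on $X_0$ *comparable* if
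$$\bigoplus F_S(-2\partial S)\subset E\subset\bigoplus F_S(2\partial S)$$
away from a finite set. The sums run over the components of the support of $E$.

**Lemma 2.2.1.** If $E$ is comparable and $L$ is one of $\mathcal O$, $H^{\pm1}$, $\mathcal O(\pm D)$, then $\chi(E\otimes L)$ is bounded above.

*Proof.* The sheaf $F_S$ is a quotient of $F$, and $F_S(-\partial S)$ is a subsheaf away from a finite set. The class $\mathcal L|_S/M$ tends to $H|_S$ as $M\to\infty$. Semistability therefore bounds the maximal and minimal slopes of $F_S$ with respect to this class.

Fix a line bundle $L'$ on $S$. Consider the subsheaf generated by the sections of $F_S^{\vee\vee}\otimes L'$, or of $F_S^\vee\otimes L'$. Its first Chern class is effective, with bounded degree for $\mathcal L/M$ and hence for $H$. As it is globally generated, its maximal $H$-slope is bounded. The Le Potier–Simpson estimate [HL, Theorem 3.3.1] bounds its space of sections. The two inclusions and Serre duality now bound $h^0(E\otimes L)$ and $h^2(E\otimes L)$. ∎

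**Lemma 2.2.2.** Suppose that $N$ exceeds a bounded constant. For $0\le k\le n$, the sheaf $\pi_*(F\otimes I_k^{-1})$ is pure and $R^1\pi_*(F\otimes I_k^{-1})$ has finite length.

*Proof.* Put $F'=F\otimes I_k^{-1}$. Let $\mathcal T$ be the torsion of $\pi_*F'$, and let $\mathcal R=R^1\pi_*F'$. Both are $\mathcal O_C$-modules: sections of $\mathcal T$ are supported on the bubbles, and $\mathcal R$ is unchanged if we restrict $F'$ to the bubbles. The sheaf $\mathcal T$ has no subsheaf of finite length. Since $\pi_*F'/\mathcal T$ is comparable and $\chi(F')=P(0)$,
$$\chi(\mathcal T)-\chi(\mathcal R)\ \text{ is bounded below.}\tag{2}$$

Let $L$ be a line bundle on a component $C_\alpha$ of $C$. A nonzero map $L\to\mathcal T$ gives a subsheaf
$$G=\pi^*L\otimes I_k|_\Pi$$
of $F$, where $\Pi$ is a connected chain of ruled surfaces over $C_\alpha$. By relative duality, a nonzero map $\mathcal R\to L$ gives a quotient of $F$ that is a subsheaf, with full support, of some
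$$G=\omega_{\Pi/C_\alpha}\otimes\pi^*L\otimes I_k|_\Pi .$$
Let $\varepsilon$ be the Euler characteristic of $G$ on a fibre of $\Pi$. In the first case $\varepsilon\ge1$. In the second, $\varepsilon\in\{-1,0\}$.

Suppose that $\Pi$ lies between the nodes $i<j$. Put $q=j-i$ and $h=H\cdot C_\alpha$. The bundles $J_l$ of the interior nodes are numerically trivial on $\Pi$. Thus
$$\mathcal L|_\Pi\equiv\pi^*(MH-(n-j)D)+qC_i .$$
By Riemann–Roch, the ratio of the linear to the quadratic coefficient of $\chi(G\otimes H^N\otimes\mathcal L^m)$ is
$$\frac{\varepsilon\,(Mh+O(n))+q\,(\deg L+Nh+O(1))}{q\,(Mh+O(n))},$$
with bounded implied constants. For $F$, this ratio is $(2N+p_1/p_2)/M$.

Now apply semistability. In the first case, $\deg L$ has an upper bound that tends to $-\infty$ with $M$. In the second case, $\deg L\ge Nh-O(1)$.

It follows that, for some $a\ge N-O(1)$,
$$H^0(\mathcal T\otimes H^a)=0\qquad\text{and}\qquad\mathrm{Hom}(\mathcal R,\omega_C\otimes H^a)=0 .$$
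Hence $\chi(\mathcal T)\le-a$ if $\mathcal T\ne0$, and $\chi(\mathcal R)\ge a$ if $\dim\mathcal R=1$. In all cases $\chi(\mathcal T)\le0\le\chi(\mathcal R)$. For large $N$, the lemma follows from (2). ∎

Fix a node $C_j$, and define $g^\pm(a,b)=\chi(G^\pm\otimes H^a\otimes J_j^b)$.

**Lemma 2.2.3.** These Euler characteristics do not change on twisting by the $J_i$ with $i\ne j$. The polynomials $g^\pm$ have bounded coefficients. The quadratic parts of $g^-$ and $g^+$ are $\frac r2(aH-bD)^2D'$ and $\frac r2(aH-bD)^2D$ respectively.

*Proof.* By symmetry we treat $G^-$. For $i>j$, the bundle $J_i$ is trivial on $Y^-$. For $i<j$, it is trivial on $Y^+$, which supports the class $[F]-[G^-]$. So the first claim follows from condition 3. Since $\bigotimes J_i=\mathcal O(-D)$, we obtain
$$g^-(a,b)=\chi(G^-\otimes H^a\otimes\pi^*\mathcal O(-bD)).$$
This gives the quadratic part.

By (1) and Lemma 2.2.2, each of $G^\pm(-C_j)$ has comparable pushforward and $R^1\pi_*$ of finite length. The same holds for $\ker(F\to F^-)$, which contains $F^+(-C_j)$ with quotient supported on $C_j$. By Lemma 2.2.1, $g^-(0,1)$ is bounded above, and
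$$g^-(0,0)\ge\chi(F^-)=P(0)-\chi(\ker(F\to F^-))$$
is bounded below. It is therefore enough to bound the linear coefficients.

At the first node we have $Y^-=D'$, and $F^-$ is itself comparable. Its Euler characteristic is bounded below, while those of its twists by $H^{\pm1}$ and $\mathcal O(\pm D)$ are bounded above. This bounds its linear coefficients. At any other node, $\pi_*G^-(-C_j)$ is comparable and has the same support. In codimension one the two sheaves differ by bounded multiples of the double curves. So the linear coefficients are bounded at every node. ∎

### 2.3 The defect of a node

For a polynomial $e$ of degree at most two, let $z(e)$ be the coefficient of $a^{-2}$ in the expansion at infinity of $p_2\,e(a+N)/P(a+N)$. Then
$$z(1)=1,\qquad z(a)=-N-p_1/p_2,\qquad z(P)=0 .$$
Put
$$e^\pm(a)=g^\pm(a,\mp\tfrac12)-\tfrac1{24}\,\partial_b^2g^\pm,\qquad z^\pm=z(e^\pm).$$
We call $z^-+z^+$ the *defect* of the node.

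**Lemma 2.3.1.** Suppose that $N$ exceeds a bounded constant. If the defect is less than $\frac12$, then $F$ is transverse at $C_j$.

*Proof.* Let $Q_0$ be the maximal subsheaf of finite length in $(G^-\oplus G^+)/F$, and let $Q$ be the quotient. There are generically surjective maps $\psi^\pm\colon G^\pm|_{C_j}\to Q$. We have $\partial_b^2g^-+\partial_b^2g^+=rD^2X_0=0$. Therefore
$$e^-+e^+-P=\operatorname{length}Q_0+\chi(Q\otimes H^a)-\tfrac12\sum_\pm\chi(G^\pm|_{C_j}\otimes H^a).$$
Write this as $-\delta a+\delta'$. By Lemma 2.2.3, $\delta'$ is bounded. The defect is $\delta(N+p_1/p_2)+\delta'$.

If one of $\psi^\pm$ is not generically injective, then $\delta\ge\frac12$. The defect is then large when $N$ is large.

Otherwise both maps are injective, because their sources are pure. In that case the defect equals
$$\operatorname{length}Q_0+\tfrac12\sum_\pm\operatorname{length}\operatorname{coker}\psi^\pm .$$
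If this is less than $\frac12$, then $Q_0=0$ and both $\psi^\pm$ are isomorphisms. ∎

Fix $N$ as in Lemmas 2.2.2 and 2.3.1, with $P(N)>0$. By Lemma 2.2.3, there is a constant $K$ independent of $n$ with $|z^\pm|\le K$. Choose $n$ and rational numbers
$$c_1>\dots>c_n,\qquad c_1>K+1,\quad c_n<-K-1,\quad c_j-c_{j+1}<\tfrac14 .\tag{3}$$

### 2.4 The linearisation

Put $P_m=P(Mm+N)$ and $V=\mathbb C^{P_m}$. Consider the quotients $V\otimes\mathcal L^{-m}\to F\otimes H^N$ with $F$ in $\mathfrak S$ that identify $V$ with $H^0(F\otimes H^N\otimes\mathcal L^m)$. Let $\mathsf Q$ be their closure in the relative Quot scheme over $B[n]$, embedded by Plücker coordinates in degree $\ell$. By Simpson's theorem [Sim], the $\mathrm{SL}(V)$-semistable points of $\mathsf Q$ are exactly these quotients.

Sections of powers of $\mathcal L$ are spanned by monomials in the generators of the $I_i$, with coefficients pulled back from $X$ and $B[n]$. Define the $j$th $T$-weight of such a monomial to be its degree in the generator $x$ of $I_j$. The relations are homogeneous if $t_{j-1}$ has $j$th weight $-1$, $t_j$ has $j$th weight $1$, and the other $t_i$ have weight $0$.

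For $\theta\in\mathbb Q^n$, call a point of $\mathsf Q$ *$\theta$-semistable* if some $\mathrm{SL}(V)$-invariant section of degree $d>0$ and $T$-weight $dP_\ell\theta$ is nonzero there. Its sheaf then belongs to $\mathfrak S$.

**2.4.1 Two filtrations.** At a node $C_j$, and for $k\ge1$, let $F^\pm_k\subset F$ consist of the sections that lie in $F^\pm(-kC_j)$ away from a finite subset of $C_j$. Then $F_k^\pm\subset G^\pm(-kC_j)$ has finite colength, and equality holds for large $k$. Put
$$W^\pm(m)=\sum_{k=1}^mh^0(F_k^\pm\otimes H^N\otimes\mathcal L^m).$$

**Lemma 2.4.1.** At a $\theta$-semistable point,
$$\frac{W^-(\ell)}{P_\ell}-\frac{W^-(m)}{P_m}\ge\theta_j\quad(j\ge1),\qquad \frac{W^+(\ell)}{P_\ell}-\frac{W^+(m)}{P_m}\ge\ell-m-\theta_{j+1}\quad(j<n).$$

*Proof.* Filter $V$ by the sections of $F^-_1\supset\dots\supset F^-_m$. Choose an adapted basis. Weight each basis vector by its level minus the average level $W^-(m)/P_m$, and add this grading to the $j$th $T$-weight.

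The generator $x$ of $I_j$ vanishes on $Y^+$, and multiplication by it raises the level by one. So every nonzero Plücker coordinate has weight at most $W^-(\ell)-P_\ell W^-(m)/P_m$. Since $t_j=0$, every nonzero $t_i$ has weight at most zero. A nonvanishing invariant section contains a nonvanishing monomial in these coordinates, of weight $dP_\ell\theta_j$. This gives the first inequality.

For the second, use the $F^+_k$ and the negative of the $(j+1)$st weight. On sections of $\mathcal L^{\ell-m}$, this weight is the degree in the other generator of $I_{j+1}$, minus $\ell-m$. That generator vanishes on $Y^-$. ∎

**2.4.2 Asymptotics.** By Lemma 2.2.3 and the midpoint rule,
$$w^\pm(m):=\sum_{k=1}^m\chi(G^\pm(-kC_j)\otimes H^N\otimes\mathcal L^m)
=m\int_0^1\Big(g^\pm\big(Mm+N,\,(n-j\mp s)m\mp\tfrac12\big)-\tfrac1{24}\partial_b^2g^\pm\Big)\,ds .$$
Hence
$$\frac{w^\pm(m)}{P_m}=\alpha_j^\pm m+\beta^\pm+\frac{\gamma^\pm}{m}+O(m^{-2}),\qquad p_2M^2\gamma^\pm=z^\pm+O(1/M).\tag{4}$$
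For the second formula, expand in powers of $Mm$. The coefficients are polynomials in $(n-j\mp s)/M$, whose own coefficients are bounded independently of $F$ and $M$.

The numbers $\alpha_j^\pm$ depend only on the quadratic parts in Lemma 2.2.3, and so not on $F$. Since $(aH-bD)^2X_0=a^2H^2X_0$, we have
$$\alpha^-_{j+1}+\alpha^+_j=1.\tag{5}$$

In the cases occurring in Lemma 2.4.1, the bundle $\mathcal L(-C_j)$ is nef on $Y^\pm$, by (1). Fujita vanishing shows that only a fixed number of the summands of $w^\pm(m)$ have higher cohomology. For those, $h^1=O(m)$ and $h^2=O(1)$ [Laz, Section 1.4.D]. Thus
$$w^\pm(m)-O(1)\le W^\pm(m)\le w^\pm(m)+O(m).\tag{6}$$
For fixed $M$ the stack $\mathfrak S$ has finite type. The errors in $m$ in (4) and (6) are therefore uniform in $F$.

*Proof of Theorem 2.1.2.* Set
$$\theta_j=\alpha_j^-(\ell-m)-\frac{c_j}{p_2M^2m},\qquad \mathfrak M_1=[\mathsf Q^{\theta\text{-ss}}/\mathrm{GL}(V)\times T].$$
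This is an open substack of $\mathrm{Coh}(\mathcal Y_1/\mathcal A_1)$. Its good moduli space is projective over $B[n]/\!/T=B$. Over $B^\circ$ the scheme $B[n]$ is a $T$-torsor, so there $\mathfrak M_1=\mathfrak M^\circ$.

Take $M$ large, then $m$ large, and then $\ell\ge m^2$ large. At every node of every sheaf in $\mathfrak M_1$, Lemma 2.4.1 and (4)–(6) give
$$z^-\le c_j+\tfrac1{10}\quad(j\ge1),\qquad z^+\le-c_{j+1}+\tfrac1{10}\quad(j<n).$$
By (3), there is no node with $j=0$ or $j=n$. Every other node has defect at most $\frac14+\frac15<\frac12$. Lemma 2.3.1 gives transversality.

Suppose that $P$ is coprime, and take $M$ to be a large prime. The integers $P_m$, as $m$ varies, then have no common factor. So every sheaf in $\mathfrak S$ is stable, and stabilisers in $\mathrm{SL}(V)\times T$ map to $T$ with finite kernel. A one-parameter subgroup that fixes a semistable point imposes a nontrivial linear condition on $\theta$. Finitely many such conditions suffice, and a small perturbation of the $c_j$ avoids them. ∎

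## 3. Logarithmic quotients as sheaves

We now twist the sheaves $E$ of $\mathfrak M_1$ by $H^N\otimes\mathcal L^m$, and continue to write $P$ for their Hilbert polynomial. They are generated by $V=H^0(E)$, which is a vector bundle on $\mathfrak M_1$. The twist is undone at the end.

### 3.1 Vanishing of higher direct images

Let $E$ be a sheaf of $\mathfrak M_1$ on a chain $Y_1$, and let $\rho\colon Y\to Y_1$ be a refinement. An *admissible quotient* is a logarithmically flat quotient $\rho^*E\to F$ with Hilbert polynomial $P$. Such a sheaf $F$ has rank $r$ on every component.

**Proposition 3.1.1.** For every admissible quotient, the map $E\to R\rho_*F$ is an isomorphism.

*Proof.* We may refine $Y$. Cut its complex $\Gamma$ by the walls $\eta=\eta(v)$, for all vertices $v$ of $\Gamma$. Every new vertex lies on one of these walls. They define a longer chain $Y'$ and a factorisation
$$Y\xrightarrow{\ f\ }Y'\longrightarrow Y_1 .$$
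By Situation 1.4.1, no vertex of $\Gamma$ lies in the interior of a two-cell of $Y'$. So the fibres of $f$ have dimension at most one. Since $F$ is globally generated and $R^1f_*\mathcal O=0$, we get $Rf_*F=f_*F$.

By the local criterion for flatness, transversality implies that $E$ is flat over the nodal curve given by the two local equations at each node. Thus $E$ is flat over the fibre of Artin fans defined by $D$, $D'$ and the walls in $\eta$. It follows that its pullback $E'$ to $Y'$ has derived pushforward $E$. The proof of Lemma 1.2.1 also applies to $E'$, for functions $\varphi$ of $\eta$. Moreover $E'$ is pure, since on each new bubble it is pulled back from a pure sheaf $E|_{C_j}$.

The map $E'\to f_*F$ is an isomorphism at the generic points, so it is injective. Choose an ample bundle $H^a\otimes\mathcal O(\varphi)$ on $Y'$, with $\varphi$ a function of $\eta$. By Lemma 1.2.1, both sheaves have Hilbert polynomial $k\mapsto P(ak)$ for it. The cokernel is therefore zero. ∎

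**Corollary 3.1.2.** The sheaf $F$ has no nonzero subsheaf of finite length, and $\mathcal K=\ker(V\otimes\mathcal O\to F)$ is locally free.

*Proof.* The first claim holds because $\rho_*F$ is pure. So $F$ is perfect and has positive depth at the closed points of the Cohen–Macaulay surface $Y$. Apply the Auslander–Buchsbaum formula. ∎

### 3.2 Openness

**Corollary 3.2.1.** For any refinement $\mathcal Y\to\mathcal A$ of $\mathcal Y_1$, the stack of pairs consisting of $E$ and an admissible quotient is an open substack of $\mathrm{Coh}(\mathcal Y/\mathcal A)$.

*Proof.* Consider the open substack where $F$ is logarithmically flat and $R^{>0}\rho_*F=0$. There $\rho_*F$ is flat over the base and commutes with base change. The further conditions that $\rho_*F$ lie in $\mathfrak M_1$ and that $\rho^*\rho_*F\to F$ be surjective are open. By Proposition 3.1.1, taking this counit is inverse to forgetting $E$. ∎

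## 4. A projective model of the relative logarithmic Quot space

**Goal 4.0.1.** Choose an expansion for each admissible quotient, in such a way that the resulting stack is projective over $\mathfrak M_1$.

The walls of this expansion pass through finitely many marks. The positions of the marks are fixed by torus stability. A first set of marks accounts for the determinant of $F$, and a second set accounts for its torsion.

### 4.1 Marks and forms

Let $\mathbb G$ be a torus acting on the fibres of a vector bundle $U$ on $\mathfrak M_1\times_{\mathcal A_1}\mathcal A$. A *mark* on a refinement is a linear function $w$ from its fan to the cocharacter lattice of $\mathbb G$. It defines a $\mathbb G$-torsor.

A *form* assigns to a family of admissible quotients and a mark $w$, on a sufficiently fine refinement, a section $u_w$ of the twist of $\mathbb P(U)$ by this torsor. We require compatibility with pullback and refinement. At a geometric point, write $\mathrm{Wt}(u_w)$ for the convex hull of the weights occurring in $u_w$.

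Call a rational character $c$ *generic* if it lies in no proper affine subspace spanned by weights of $U$. Then $u_w$ is stable for the linearisation $c$ exactly when $c\in\mathrm{Wt}(u_w)$. In that case we call $w$ *$c$-stable*. This condition is open.

**Lemma 4.1.1.** Fix a form and an admissible quotient over a point or a trait. At the closed point, the polytopes $\mathrm{Wt}(u_w)$ subdivide a convex polytope $\Omega$. If $c\in\Omega$ is generic, then after subdividing the base there is a unique $c$-stable mark on the cone $\sigma$ of the closed point.

*Proof.* Adjoin $w$ as a free parameter, and subdivide so that the form is defined. After subdividing $\sigma$, the resulting toric variety is flat over that of $\sigma$. Its fibre over the closed point is a proper union of $\mathbb G$-toric varieties. This union is dual to a polyhedral decomposition of the real cocharacter space, and the form maps it equivariantly to $\mathbb P(U)$.

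The pullback of $\mathcal O(1)$ is equivariant and nef, so it defines a convex piecewise linear function. With the appropriate sign convention, its subdifferential at $w$ is $\mathrm{Wt}(u_w)$. These subdifferentials subdivide a convex polytope. A generic point of this polytope lies in exactly one of them, and that one belongs to a vertex. The position of this vertex is a linear function on $\sigma$. ∎

In both applications, $\Omega$ does not depend on the quotient. We then fix a finite set of generic points of $\Omega$, called *thresholds*. We choose it to meet every full-dimensional polytope in $\Omega$ whose vertices are weights of $U$. It has the following property.

> $(\ast)$ If $u_w$ has finite stabiliser in $\mathbb G$, then $w$ is the $c$-stable mark for some threshold $c$.

### 4.2 The first marks

Let $\mathsf W$ be the fibre product over $X$ of the bundles $\mathbb P(\mathcal O\oplus\mathcal O(X_j))$. The torus $\mathbb G=\mathbb G_m^\nu$ acts on it. Twist the product of the tautological bundles by a large power of $H$. This gives a very ample bundle $\mathcal O_{\mathsf W}(1)$ that remains nef over $B$ after subtracting any one of the $2\nu$ boundary divisors. Embed $\mathsf W$ over $B$ by a finite-dimensional representation $\mathcal S$, with weights in $\{0,1\}^\nu$.

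**Construction 4.2.1.** Suppose that $Y$ is cut by the walls $\xi_j=w_j$. The ratios of the $x_j$ to the monomials defined by the $w_j$ give a morphism $f_w\colon Y\to\mathsf W$. The maximal minors of $\mathcal K\to V\otimes\mathcal O$ give a map $\bigwedge^rV\to H^0(\det F)$. Let $Z_s$ be the zero divisor of $s\in\bigwedge^rV$.

The equations $s=h_1=h_2=0$ cut out a flat complete intersection in
$$Y\times\mathbb P(\textstyle\bigwedge^rV)\times\mathbb P(\mathcal S)\times\mathbb P(\mathcal S),$$
because the minors have no common zero at the generic points of $Y$. Its pushforward to the three projective spaces is a relative Cartier divisor [KM]. Let $u_w$ be the equation of this divisor. For fixed general $s$, it is the Chow form of $f_{w*}Z_s$.

By Lemma 1.2.1, the multidegree of $u_w$ depends only on $P$. In particular, $f_{w*}Z_s$ has a fixed degree $d>0$. If each $w_j$ lies outside $[0,\tau]$, then $f_w$ maps into a $\mathbb G$-fixed component of $\mathsf W$. These marks realise all corners of the box spanned by the possible weights. So $\Omega$ is this box.

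Adjoin to $\mathcal A_1$ one mark $w^c$ for each threshold $c$. Add the walls
$$\langle\mu,\xi-w^c\rangle=0,\qquad\mu\in\mathbb Z^\nu,\quad|\mu_j|\le d .$$
This defines a family of expansions $\mathcal Y'\to\mathcal A'$, whose complexes we denote by $\Gamma'$. We say that the *first marks are stable* if every $w^c$ is $c$-stable.

**Lemma 4.2.2.** Suppose that the first marks are stable and that the complex $\Gamma$ of $Y$ refines $\Gamma'$. Let $Z=Z_s$ for general $s$.

1. If the interior of a cell of $\Gamma$ lies in an open two-cell of $\Gamma'$, then its closed stratum is disjoint from $Z$.
2. If a vertex $v$ lies in an open edge of $\Gamma'$, then $Z\cap O(v)$ is a finite union of orbits of the one-parameter subgroup in the direction of this edge.

*Proof.* The sheaf $F$ is locally free at the generic point of each stratum, so $Z$ contains no stratum. Let $\Theta$ be the union of the edges of $\Gamma$ whose double curves meet $Z$.

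Call $v$ *essential* if $Z\cap O(v)$ is nonempty and is not invariant under any one-parameter subgroup of the torus acting on $O(v)$. Suppose that $v$ is not essential and that $Z\cap O(v)$ is nonempty. This curve is then a union of orbits in one direction. Their closures avoid the point strata. So near $v$, the set $\Theta$ is a straight line through $v$ in that direction. In particular, each maximal segment of $\Theta$ in a triangle of $\Delta$ ends at essential vertices.

Every essential vertex $v$ is a mark. Indeed, a one-parameter subgroup of $\mathbb G$ that fixes $u_v$ preserves each component of $f_{v*}Z$. The map $f_v$ identifies $O(v)$ with a torsor for a subtorus of $\mathbb G$, over a stratum of $X_0$. Since $\mathbb G$ acts over $X$, and freely along $f_v(O(v))$, the subgroup lies in this subtorus. It preserves $Z\cap O(v)$, so it is trivial. Now apply $(\ast)$.

Let $(e_j)$ be the primitive direction of an edge of $\Theta$ at a vertex $v$. Some component of $Z\cap Y_v$ meets the corresponding double curve. Its image under $f_v$ meets one of the two $j$th boundary divisors of $\mathsf W$ with multiplicity at least $|e_j|$. By the choice of $\mathcal O_{\mathsf W}(1)$, we get $|e_j|\le d$.

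Thus $\Theta$ lies in the one-skeleton of $\Gamma'$, and every essential vertex is a vertex of $\Gamma'$. Both assertions follow from the description of the remaining vertices. ∎

Away from $Z$, the quotient $F$ is locally free. It is given there by a morphism to the affine open set $\{s\neq0\}$ of a Grassmannian. Hence, if $\rho$ is a refinement map with source $Y$,

> $(\ast\ast)$ near any fibre of $\rho$ that is disjoint from $Z$, the quotient $F$ is the pullback of a locally free quotient.

### 4.3 The second marks

Assume from now on that the first marks are stable. Fix $j$. Adjoin to $\mathcal A'$ a parameter $b$ and the wall $\xi_j=b$. Write $Y_b$ for the resulting expansions.

Before we divide by the new factor $\mathbb G_m$, the total space of this family is projective over $\mathcal A'$. Embed it equivariantly, using a bundle $A=H^a\otimes\mathcal O(\varphi)$ and a vector bundle $\mathcal S_j$ of its sections. Suppose that $Y$ refines $Y_b$, with map $f_b\colon Y\to Y_b$. Let $\overline F$ be the image of $V\otimes\mathcal O$ in $f_{b*}F$.

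**Lemma 4.3.1.** We have $R^{>0}f_{b*}F=0$, and $f_{b*}F/\overline F$ has finite length.

*Proof.* The map $f_b$ is an isomorphism over the open strata. By Lemma 4.2.2, the divisor $Z$ misses the fibres over the point strata and over the generic points of the double curves. There $(\ast\ast)$ applies. Finitely many fibres remain, and they have dimension at most one. Their higher direct images vanish because $F$ is globally generated. ∎

The Hilbert polynomial of $\overline F$ is therefore $P(ak)$ minus a nonnegative constant. By adding isolated points of the ambient projective space to $\overline F$, we obtain a quotient of $V\otimes\mathcal O$ with Hilbert polynomial exactly $P(ak)$. So the regularity of $\overline F$, and of its kernel in $V\otimes \mathcal O$ on that projective space, has a uniform bound. Fix $k$ with $k-1$ above this bound. In families, the spaces $H_i=H^0(F\otimes A^i)$ are vector bundles for $i=k-1,k$.

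**Construction 4.3.2.** Put $q=\operatorname{rk}H_k-\operatorname{rk}H_{k-1}$. An element $h\in\mathcal S_j$ and $q$ elements of $V\otimes\mathrm{Sym}^k\mathcal S_j$ define a map
$$H_{k-1}\oplus\mathcal O^q\longrightarrow H_k .$$
Let $u_b$ be its determinant, as a polynomial in these elements. For general $h$, multiplication by $h$ is injective, by Corollary 3.1.2. Its cokernel is $H^0(\overline F|_{h=0}\otimes A^k)$, which is generated by $V\otimes\mathrm{Sym}^k\mathcal S_j$. So $u_b$ is nonzero at every point, and it defines a form.

For $b\gg0$ and for $b\ll0$, the fibre $Y_b$ is fixed pointwise by $\mathbb G_m$. The weight of $A$ there does not depend on the point of $\mathcal A'$. Hence $\Omega$ is a fixed interval.

For each $j$ and each threshold $c$, adjoin to $\mathcal A'$ a mark $b^{j,c}$ and the wall $\xi_j=b^{j,c}$. This defines the family $\mathcal Y\to\mathcal A$ of Theorem A. Denote its complexes by $\Gamma''$.

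**Lemma 4.3.3.** Suppose that all marks are stable and that $\Gamma$ refines $\Gamma''$. Let $v$ be a vertex of $\Gamma$ in an open edge of $\Gamma''$ that is contained in an edge $e$ of $\Gamma'$. Then the quotient $F|_{O(v)}$ is invariant under the one-parameter subgroup in the direction of $e$.

*Proof.* Choose $j$ such that $\xi_j$ is nonconstant on $e$, and put $b=\xi_j(v)$. This is none of the marks $b^{j,c}$. By $(\ast)$, the form $u_b$ is fixed by $\mathbb G_m$.

For general $h$, the form determines the kernel of
$$V\otimes\mathrm{Sym}^k\mathcal S_j\to H^0(\overline F|_{h=0}\otimes A^k).$$
By regularity, it determines the quotient $\overline F|_{h=0}$. So $\overline F$ and any translate of it agree on a general hyperplane, and hence away from a finite set. Neither has a subsheaf of finite length, so they are equal.

Finally, $O(v)$ is an open stratum of $Y_b$, on which $\overline F=F$. The group $\mathbb G_m$ acts on it through a nonzero multiple of the direction of $e$. ∎

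### 4.4 Descent

**Proposition 4.4.1.** Let $F$ be an admissible quotient over a trait $S$, on a refinement $\rho\colon Y_S\to\mathcal Y_S$. If all marks are stable, then $F$ is the pullback of an admissible quotient on $\mathcal Y_S$.

*Proof.* We show that $\mathcal K$ is trivial near the fibre of $\rho$ over each closed point $p$. This is clear if $p$ lies in an open stratum. Suppose that $p$ is a point stratum, or that it lies on a double curve whose open edge is in an open two-cell of $\Gamma'$. Then the claim follows from Lemma 4.2.2(1) and $(\ast\ast)$.

In the remaining case, the fibre is a reduced chain of rational curves. Each curve is a ruling of a component $Y_v$, with $v$ as in Lemma 4.3.3. By that lemma, $F|_{O(v)}$ is pulled back from the open double curve. By logarithmic flatness, $F|_{Y_v}$ has no sections supported on the boundary. So it is also a pullback over that curve, and so is its kernel $\mathcal K|_{Y_v}$. Thus $\mathcal K$ is trivial on the chain.

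The graded pieces $\mathfrak m_p^i\mathcal K/\mathfrak m_p^{i+1}\mathcal K$ are globally generated sheaves on the chain, so their $H^1$ vanishes. By the theorem on formal functions, the trivialisation extends to a neighbourhood.

It follows that $\mathcal K=\rho^*\mathcal K''$ for a vector bundle $\mathcal K''$, with a map to $V\otimes\mathcal O$. This map is injective on every stratum of the closed fibre, because each such stratum is dominated by a stratum of $Y$. Its cokernel is therefore logarithmically flat over $S$. The cokernel pulls back to $F$ and equals $R\rho_*F$, so it is admissible. ∎

### 4.5 Properness and projectivity

Let $\mathfrak G$ be the stack of admissible quotients on $\mathcal Y\to\mathcal A$ for which all marks are stable. It is open in a relative Quot scheme $\mathfrak Q$ over $\mathfrak M_1\times_{\mathcal A_1}\mathcal A$, with a Hilbert polynomial fixed by Lemma 1.2.1. So $\mathfrak G$ has finite type. By Corollary 3.2.1, it is open in $\mathrm{Coh}(\mathcal Y/\mathcal A)$.

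**Theorem 4.5.1.** The morphism $\mathfrak G\to\mathfrak M_1$ is proper with finite inertia, and is an isomorphism over $B^\circ$. It carries a line bundle that is relatively ample on the relative coarse space.

*Proof.* Let $\mathfrak Q'\to\mathfrak Q$ be the bundle whose fibre is the product, over all marks, of the stable loci in the spaces $\mathbb P(U)$. The forms give a section over $\mathfrak G$, and hence an immersion $\mathfrak G\to\mathfrak Q'$.

We can build $\mathfrak Q'$ from $\mathfrak M_1$ in five steps.

1. Take the product of the stacks $[\mathbb P(U)^{c\text{-st}}/\mathbb G]$ for the first marks.
2. Pull back the morphism $\mathcal A'\to\mathcal A_1\times\prod B\mathbb G$.
3. Take the product of the quotient stacks for the second marks.
4. Pull back the morphism $\mathcal A\to\mathcal A'\times\prod B\mathbb G_m$.
5. Take the relative Quot scheme.

Steps 1 and 3 are torus quotients of projective bundles, with no strictly semistable points. The other steps are projective morphisms. So $\mathfrak Q'\to\mathfrak M_1$ is proper with finite inertia and has a relatively ample bundle. For properness of $\mathfrak G$, it remains to prove the existence part of the valuative criterion.

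Let $S\to\mathfrak M_1$ be a trait, with a lift of its generic point to $\mathfrak G$. The toric variety of $\mathcal A$ is proper over that of $\mathcal A_1$. So the generic map to $\mathcal A$ has some extension to $S$. By Theorem 1.3.1, the quotient of $V\otimes\mathcal O$ extends to a logarithmically flat quotient on a refinement. By flatness over $S$, it factors through $E$. It is therefore admissible.

Apply Lemma 4.1.1, first for the first marks and then for the second. This gives new marks that are stable on all of $S$. By uniqueness, they agree with the given marks on the cone of the generic point. They define a new extension $S\to\mathcal A$ of the generic map. After passing to a common refinement, Proposition 4.4.1 gives the required morphism $S\to\mathfrak G$.

Over $B^\circ$, all expansions are trivial and the only admissible quotient is $E$ itself. Lemma 4.1.1 for the zero cone shows that the stable marks exist and are zero. So $\mathfrak G=\mathfrak M_1$ there. ∎

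## 5. The logarithmic moduli space

### 5.1 Construction

*Proof of Theorem A.* Let $\mathcal N$ be the relatively ample bundle from Theorem 4.5.1. It is a product of bundles pulled back from $\mathcal A$ and of the determinant lines in which the forms and Plücker coordinates take their values. After taking a power and twisting by a power of $\det V$, we may assume that the scalars act trivially on $\mathcal N$.

Let $M_1$ be the good moduli space of $\mathfrak M_1$. Define $\mathfrak M\subset\mathfrak G$ as the union of the nonvanishing loci of sections of positive powers of $\mathcal N$, taken over affine open subsets of $M_1$. These loci are cohomologically affine. By [Alp, Theorems 4.16 and 11.5], the stack $\mathfrak M$ has good moduli space
$$\operatorname{Proj}_{M_1}\bigoplus_{k\ge0}(\mathfrak G\to M_1)_*\mathcal N^k ,$$
which is projective over $M_1$, and hence over $B$.

Consider a polystable sheaf $E$ over $B^\circ$. Let a one-parameter subgroup act on it with weight $i$ on a summand $E_i$. Each $E_i$ has Hilbert polynomial $(\operatorname{rk}E_i/r)P$. The weight on each of the determinant lines is therefore a fixed multiple of $\sum i\operatorname{rk}E_i$. Since the scalars act trivially on $\mathcal N$, its weight is zero. The group $\mathrm{Aut}(E)$ is a product of general linear groups, so it acts trivially on $\mathcal N$. By [Alp, Theorem 10.3], the bundle $\mathcal N$ descends to $M_1$ over $B^\circ$. Hence $\mathfrak M$ contains all of $\mathfrak M^\circ$.

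Transversality follows from Corollary 3.1.2, after undoing the twist of Section 3.

If $P$ is coprime, the rigidifications of $\mathfrak M_1$ and $\mathfrak G$ are proper Deligne–Mumford stacks, and $\mathfrak M=\mathfrak G$. An endomorphism of $F$ is determined by its effect on $E=\rho_*F$, because $E$ generates $F$. So $F$ is simple. ∎

### 5.2 Virtual classes

*Proof of Theorem B.* In a semistable degeneration $h^1(\mathcal O)$ is constant. So every expansion has $H^1(Y,\mathcal O)=0$, and consequently $H^1(\Delta,\mathbb Q)=0$. Any compatible system of integral slopes on the cells of $\Gamma$ can then be integrated along paths. It comes from a piecewise linear function defined over the whole cone $\sigma$.

The Picard space of $\mathcal Y/\mathcal A$ is unramified over $\mathcal A$. The bundles $L\otimes\mathcal O(\varphi)$ are local sections of it. They sweep out an open subspace $\mathcal A_L$, which is étale over $\mathcal A$. Its preimage $\mathsf M_L$ is therefore open.

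To see that $\mathsf M_L$ is closed, take a trait $S\to\mathsf M$ with a generic isomorphism $\det F\cong L\otimes\mathcal O(\varphi)$. Each component of $Y_S$ is normal and toroidal. On it, the isomorphism identifies $\det F\otimes L^{-1}$ with the bundle of a Cartier divisor supported on the boundary. This assigns integral slopes to the cells of the closed fibre, and the slopes agree along common strata. They integrate to an extension $\tilde\varphi$ of $\varphi$.

On each component, the generic isomorphism extends to an isomorphism $\det F\cong L\otimes\mathcal O(\tilde\varphi)$ after multiplication by a power of the uniformiser. The generic fibre is connected, so these powers are equal. Thus the closed point lies in $\mathsf M_L$.

Each $F$ is perfect on a Gorenstein surface. By Serre duality, $\mathrm{Ext}^i(F,F)=0$ for $i>2$. Pull back the derived determinant map [STV] to $\mathcal A_L$. Since $F$ is simple, this gives a perfect obstruction theory for $\mathsf M_L\to\mathcal A$ with obstruction spaces $\mathrm{Ext}^2(F,F)_0$. This proves (1).

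The stack $\mathcal A$ is flat over $B$, and virtual pullback commutes with Gysin maps [Man]. Apply virtual pullback to the fundamental classes of the fibres of $\mathcal A$. This proves (2).

If $\omega_{X/B}$ is trivial, then so is $\omega_Y$ for every expansion. Serre duality gives $\mathrm{Ext}^2(F,F)_0=\mathrm{Hom}(F,F)_0^\vee=0$. So $\mathsf M_L$ is smooth over $\mathcal A$, which is logarithmically étale over $B$. This proves (3). ∎

## 6. Examples

### 6.1 Higher cohomology at a triple point

Near a triple point $xyz=t$, let $E$ be the cokernel of $(x,y,z)\colon\mathcal O\to\mathcal O^3$. Its special fibre is torsion-free. Put $t=s^3$ and blow up the origin. The new component is the cubic surface $S=\{xyz=s^3\}\subset\mathbb P^3$.

The strict transform of $E$ is the vector bundle $F$ in the sequence
$$0\to\mathcal O(S)\to\mathcal O^3\to F\to0 .$$
It is the limit chosen by the logarithmic Quot space. However,
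$$R^1\pi_*F=R^2\pi_*\mathcal O(S)=H^2(S,\omega_S)=\mathbb C,$$
and no twist by $H$ removes this group. So Proposition 3.1.1 fails without the transversality obtained in Section 2.

### 6.2 Torsion along a contracted curve

Near a double curve of $D'$, write the total space after a quadratic base change as $uv=t^2$, with a further coordinate $y$. Let $E$ be the ideal of the section $u=v=t$, $y=0$. Blowing up $u=v=t=0$ inserts one bubble.

The strict transform $F$ of $E$ is the ideal of the union of two curves: the lifted section, and the ruling $R$ of the bubble over $y=0$. It is logarithmically flat and satisfies $R\rho_*F=E$. The torsion of its special fibre is $\mathcal O_R(-1)$. Torsion of this kind is the reason for the second marks in Section 4.3.
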